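\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\def\In{\operatorname{in}} \def\reg{\operatorname{reg}}
\def\Proj{\operatorname{Proj}} \def\To{\longrightarrow}
\def\sk{\smallskip\par}
\def\aa{\mathfrak a} \def\bb{\mathfrak b}
\def\cO{\mathcal O} \def\cT{\mathcal T} \def\cY{\mathcal Y}

\begin{document}
\title{Reverse lexicographic initial ideals\\ in arbitrary coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
This paper shows that an ideal generated by forms of degree at most $d$ in $n$
variables has a reverse lexicographic Gr\"obner basis of degree at most
$(Cd)^{1.696^{n-1}}$, for every choice of coordinates and over every field.
In the earlier bounds the exponent grows like $2^n$.
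\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be any field, $S=k[x_1,\ldots,x_n]$ with $n\ge2$, and let $I\subset S$ be
a non-zero proper ideal generated by forms of degree at most $d$. We write
$\In(I)$ for its initial ideal in the reverse lexicographic order with
$x_1>\cdots>x_n$, and $\delta(I)$ for the largest degree of a minimal generator
of $\In(I)$. Thus $\delta(I)$ is the degree of the reduced Gr\"obner basis of $I$.

In general coordinates $S/\In(I)$ and $S/I$ have the same Castelnuovo-Mumford
regularity [BS], and this is at most $(2d)^{2^{n-2}}$ [Ga], [Gi], [CS]. Trung [T]
showed how to read $\reg(S/I)$ from $\In(I)$ by giving the last variables the
values $0$ and $1$, provided certain numbers $c_i(I)$ produced by these
evaluations are finite. However, Gr\"obner bases are computed in the coordinates
in which the problem is given. There the $c_i(I)$ may be infinite, and
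$\delta(I)$ may be far larger than the regularity. For this situation one has
had only the bounds that hold for all term orders, due to Dub\'e [D], Hoa [Ho],
Mayr and Ritscher [MR], and Hashemi, Parnian and Seiler [HPS]. In the worst case
the exponent of $d$ in these bounds is at least $2^{n-2}$.\sk

Our purpose is to show that for the reverse lexicographic order the base $2$ can
be lowered, with no hypothesis on the coordinates. Define
$$e_1=1,\quad e_2=2,\quad e_3=3,\qquad e_j=e_{j-1}+2e_{j-3}\quad(j\ge4).$$
The sequence begins $1,2,3,5,9,15,25,43$, and $e_j\le\lambda^j$, where
$\lambda=1.6956\ldots$ is the real root of $x^3=x^2+2$. We prove that there is an
absolute constant $C$ such that
$$\delta(I)\le(Cd)^{e_{n-1}}\qquad\text{and}\qquad
\reg(S/\In(I))\le(Cd)^{e_{n-1}}$$
(Theorem \ref{main}). For inhomogeneous polynomials the same holds with $e_n$ in
place of $e_{n-1}$, and the bound then covers the cofactors as well
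(Corollary \ref{affine}).\sk

The proof also measures what each special variable costs. Let
$\varphi=(1+\sqrt5)/2$. If only the last $r$ variables are special, then for
fixed $n$
$$\delta(I)=O\big(d^{\,2^r\varphi^{n-1-r}}\big)$$
(Theorem \ref{few}). The case $r=1$ of the argument bounds the regularity of the
homogenization of an ideal in $n$ variables by $O(d^{2\varphi^{n-2}})$.\sk

The exponent $e_{n-1}$ is best possible for $n\le4$. We do not determine the
true rate of growth for large $n$. Yap's refinement [Y] of the examples of Mayr
and Meyer [MM] shows that the base cannot be less than $\sqrt2$, so a gap
remains.\sk

The method starts from the evaluations of [T]. Instead of the values $0$ and $1$
we use all the ideals $(I:x_n^a)+(x_n)$, and we repeat this with
$x_{n-1},x_{n-2},\ldots$. We call the resulting ideals the layers of $I$. They
are no longer generated in low degree. We estimate their cohomology on general
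linear spaces of increasing dimension, by the induction of Mumford [Mu] as used
in [BM] and [CS]. In that induction the exponent doubles with each dimension. To
avoid the doubling we construct forms of controlled degree which annihilate the
obstruction to lifting from a linear section (Proposition \ref{ann}). This is a
variant of Hermann's use of Cramer's rule [He]; for other uses of Fitting ideals
in regularity bounds see [GLP] and [CFN]. The main work is to bound the degrees
of these forms independently of the exponents $a$.\sk

Section 2 collects the tools on general linear sections, and Section 3
introduces the layers. Their cohomology is estimated in Section 4 and the
annihilating forms in Section 5. The resulting recursion is solved in Section 6.

\section{General linear sections}

Neither initial ideals nor regularity change under a field extension, so we
assume that $k$ is algebraically closed. Modules over $S$ are graded, finitely
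generated and zero in negative degrees. We write $H^q(M)$ for local cohomology
with support in $(x_1,\ldots,x_n)$, and $\ell$ for length.

Only finitely many modules will occur. Choose linear forms $y_0,\ldots,y_{n-1}$
which are general with respect to all of them. For $-1\le j\le n-1$ put
$$M|_j:=M/(y_{j+1},\ldots,y_{n-1})M,\qquad M^{(j)}:=M|_j/H^0(M|_j).$$
Let $L_j=\Proj S|_j\cong\mathbb P^j$, and let $h^q_j(M,s)$ be the dimension of the
$q$th cohomology of the sheaf of $M|_j(s)$ on $L_j$. We set
$$\tau_j(M):=\min\{\tau\ge0|\ H^0(M|_j)_s=0\text{ for all }s\ge\tau\}.$$
All numbers defined in this way are independent of the general choice.

Since general linear forms are filter-regular, the higher Tor modules of $M$ and
$S|_j$ have finite length. Hence exact sequences of modules give exact sequences
of sheaves on $L_j$. Moreover $y_j$ is a non-zerodivisor on $M^{(j)}$, and
$M^{(j)}/y_jM^{(j)}$ is the quotient of $M|_{j-1}$ by a submodule of finite
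length.

\begin{Lemma}\label{reg}
Let $j\ge0$ and $\tau\ge\tau_i(M)$ for $-1\le i<j$.

{\rm(a)} Let $E$ be a module with a linear non-zerodivisor $y$ such that $E/yE$
is the quotient of $M|_{j-1}$ by a submodule of finite length. Then
$\reg E<\tau$. In particular $\reg M^{(j)}<\tau$.

{\rm(b)} If $H^0(M|_j)$ is annihilated by forms of degree at most $D$ which have
no common zero in $L_j$, then $\tau_j(M)\le\tau+(j+1)D$.
\end{Lemma}

\begin{proof}
(a) The module $H^0(E/yE)$ is a quotient of $H^0(M|_{j-1})$, and the higher local
cohomology of $E/yE$ is that of $M^{(j-1)}$. Induction on $j$ gives
$\reg E=\reg(E/yE)<\tau$.

(b) The module $M|_j$ is generated in degrees $<\tau$, and by (a) the relations
of $M^{(j)}$ are generated in degrees $\le\tau$. So $H^0(M|_j)$ is generated in
degrees $\le\tau$. Its annihilator contains all forms of degree $(j+1)D$.
\end{proof}

For a cyclic module $A=S/J$ and for an arbitrary module $T$ we put
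\begin{align*}
\gamma_j(A)&:=\max_{s\ge-1}\ \sum_{q\ge1}\dim H^q(A^{(j)})_s,\\
\gamma'_j(T)&:=h^0_j(T,-1)+\max_{s\ge-1}\ \sum_{q\ge1}h^q_j(T,s).
\end{align*}
Note that $\sum_{q\ge0}h^q_j(A,-1)\le\gamma_j(A)$. The next lemma is Mumford's
estimate.

\begin{Lemma}\label{mumford}
Let $j\ge1$ and $\sigma\ge1$.

{\rm(a)} If $\reg A^{(j-1)}<\sigma$, then
$\sum_{q\ge1}h^q_j(A,-1)\le\sigma\gamma_{j-1}(A)$ and
$$\gamma_j(A)\le h^0_j(A,-1)+2\sigma\gamma_{j-1}(A).$$

{\rm(b)} If $h^q_{j-1}(T,s)=0$ for $q\ge1$ and $s\ge\sigma$, then
$\sum_{q\ge2}h^q_j(T,-1)\le\sigma\gamma'_{j-1}(T)$ and
$$\gamma'_j(T)\le h^0_j(T,-1)+h^1_j(T,-1)+2\sigma\gamma'_{j-1}(T).$$
\end{Lemma}

\begin{proof}
For $s\ge-1$ the long exact sequence of multiplication by $y_j$ gives
\begin{align*}
\dim H^q(A^{(j)})_s&\le\sum_{s'>s}\dim H^{q-1}(A^{(j-1)})_{s'}\qquad(q\ge2),\\
\dim H^1(A^{(j)})_s&\le h^0_j(A,-1)+\sum_{0\le s'\le s}\dim H^1(A^{(j-1)})_{s'}.
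\end{align*}
Only the degrees $0\le s'<\sigma$ contribute, which proves (a). Part (b) is the
same argument for sheaf cohomology.
\end{proof}

Now let $\aa\ne0$ be a homogeneous ideal, regarded as a module. For $j\ge0$ the
module $\aa^{(j)}$ is the image of $\aa$ in $S|_j$. Put
$N_j(\aa):=H^0((S/\aa)|_j)$. For a non-zero linear form $z\in S|_j$ define
$$\kappa(\aa,z):=\ell\big(H^0(\aa^{(j)}/z\aa^{(j)})\big),\qquad
\kappa_j(\aa):=\kappa(\aa,y_j).$$
We have $\kappa_0(\aa)=1$. For $j\ge1$ we have $N_j(\aa)\cong H^1(\aa^{(j)})$, so
$\kappa_j(\aa)$ is the length of the kernel of $y_j$ on $N_j(\aa)$, which is also
the length of the cokernel. For all $j\ge0$ and all $s$,
\begin{equation}\label{basic}
\dim N_j(\aa)_s\le\kappa_j(\aa),\qquad
N_j(\aa)/y_jN_j(\aa)\subseteq N_{j-1}(\aa).
\end{equation}

\begin{Proposition}\label{ann}
Let $j\ge1$, let $p\in L_j$ be a closed point, and let $z\in S|_j$ be a non-zero
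linear form with $z(p)=0$. Then $H^0(\aa|_j)$ is annihilated by a form $\Delta$
with $\Delta(p)\ne0$ and $\deg\Delta\le\kappa(\aa,z)$.
\end{Proposition}

\begin{proof}
Let $E$ be the quotient of $\aa^{(j)}/z\aa^{(j)}$ by its $H^0$. Choose a linear
non-zerodivisor $y$ on $E$ with $y(p)\ne0$. Then $E$ is a graded free
$k[y]$-module, in general of infinite rank. Let $B\subset\aa$ be a set of forms
which maps to a basis. Lift $y$ and $z$ to $S$ and put
$$R=k[y,z,y_{j+1},\ldots,y_{n-1}],\qquad\bar R=k[y,z].$$

The set $B$ is linearly independent over $R$. Indeed, a non-trivial relation can
be divided by a power of $y_{n-1}$ and then reduced modulo $y_{n-1}$, and it
stays non-trivial. Continuing with $y_{n-2},\ldots,y_{j+1}$ and finally with $z$,
we would obtain a non-trivial relation in $E$ over $k[y]$. So $G:=RB$ is a free
$R$-module.

Put $W=\aa/G$. The module $W/(z,y_{j+1},\ldots,y_{n-1})W$ has finite length by
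the choice of $B$. By Nakayama's lemma $W$ is finitely generated over $R$, and
the prime ideal $(z,y_{j+1},\ldots,y_{n-1})$ is not in its support. Let
$\Delta\in R$ be the greatest common divisor of the zeroth Fitting ideal of $W$.
It does not lie in this prime ideal, so $\Delta(p)\ne0$.

The form $\Delta$ annihilates $W$ locally at all primes of $R$ of height one.
Since $G$ is free and $\aa$ is torsion-free, it follows that
$\Delta\aa\subseteq G$. Therefore multiplication by $\Delta$ on
$\aa|_j=\aa\otimes_R\bar R$ factors through a free $\bar R$-module. Hence it
kills the torsion submodule $H^0(\aa|_j)$.

Fitting ideals commute with base change, so $\deg\Delta$ is at most the length of
the sheaf of $W\otimes_R\bar R$ on $\Proj\bar R$. This is also the sheaf of
$\bar W:=\aa^{(j)}/\bar RB$, and its length is at most $\ell(\bar W/z\bar W)$. By
the choice of $B$ we have $\bar W/z\bar W\cong H^0(\aa^{(j)}/z\aa^{(j)})$.
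\end{proof}

\section{Layers of an ideal}

Put $t_i=x_{n+1-i}$. For $\alpha=(\alpha_1,\ldots,\alpha_i)\in\mathbb N^i$ define
$$J_0=I,\qquad J_l=(J_{l-1}:t_l^{\alpha_l})+(t_l)\quad(1\le l\le i).$$
We call $J_\alpha:=J_i$ a {\it layer of depth} $i$. Since ascending chains
stabilize, $I$ has only finitely many layers. With $\alpha$ we also associate the
{\it staircase ideals}
$$\aa_l=I+(m_1,\ldots,m_l),\qquad
m_l=t_1^{\alpha_1}\cdots t_{l-1}^{\alpha_{l-1}}t_l^{\alpha_l+1}.$$
Put $w_0=0$ and $w_l=\deg m_l$. Then $0\le w_l-w_{l-1}\le\alpha_l+1$.

The identity $(\bb+(ut)):u=(\bb:u)+(t)$ shows by induction that
$\aa_l:t_1^{\alpha_1}\cdots t_l^{\alpha_l}=J_l$. Consequently
\begin{equation}\label{stair}
\aa_l/\aa_{l-1}\cong\big(S/(J_{l-1}:t_l^{\alpha_l+1})\big)(-w_l),\qquad
\aa_i/\aa_{l-1}\subseteq\big(S/(J_{l-1}:t_l^{\alpha_l})\big)(1-w_l).
\end{equation}

\begin{Lemma}\label{revlex}
Let $t_1^{\alpha_1}\cdots t_i^{\alpha_i}u$ be a minimal generator of $\In(I)$,
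where $u$ is a monomial in $x_1,\ldots,x_{n-i}$. Then $u$ is a minimal generator
of $\In(J_\alpha)$. For $l\le i$, the exponent $\alpha_l$ is at most the least
$a$ with $J_{l-1}:t_l^a=J_{l-1}:t_l^\infty$.
\end{Lemma}

\begin{proof}
In the reverse lexicographic order, passing to the initial ideal commutes with
adding the last variable and with the colon by its powers [E, Proposition 15.12].
Hence $\In(J_\alpha)$ is the layer of $\In(I)$ with index $\alpha$. This means
that $t_1^{\alpha_1}\cdots t_i^{\alpha_i}u\in\In(I)$ if and only if
$u\in\In(J_\alpha)$, which gives the first assertion. If $\alpha_l$ exceeded the
stated bound, lowering it by one would not change $J_\alpha$, contrary to
minimality.
\end{proof}

Fix $r$ with $0\le r\le n$, and from now on consider only layers and staircase
ideals of depth at most $r$. A layer $J$ of depth $i<r$ is called a {\it parent},
and we then write $t=t_{i+1}$. For $a\ge0$ put
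$$U=J:t^a,\qquad U^+=J:t^{a+1},\qquad J'=U+(t),\qquad T=U^+/U.$$
We call $U$ a {\it colon} of $J$. There are exact sequences
\begin{equation}\label{seq}
\begin{gathered}
0\To(S/U^+)(-1)\To S/U\To S/J'\To0,\\
0\To T\To S/U\To S/U^+\To0,
\end{gathered}
\end{equation}
and multiplication by $t^a$ embeds $(S/U)(-a)$ into $S/J$. We only use exponents
$a$ and $\alpha_l$ up to the point where the chains $J:t^a$ of all parents have
become stationary. Thus finitely many modules occur, as promised.

We attach five numbers to each level $j=0,\ldots,n-1$.
\begin{itemize}
\item $\nu_j$ is the least $\nu$ such that $J:t^\nu$ and $J:t^\infty$ give the
same sheaf on $L_j$ for every parent $J$.
\item $b_j$ is the maximum of $h^0_j(S/J,-1)$ over all parents. If $r=0$, then
$b_j=\nu_j=0$.
\item $P_j$ is the maximum of $P_{j-1}$, of $\ell(N_{j-1}(I))$, of $\gamma_j(S/J)$
for all layers $J$, and of all $\gamma'_j(T)$.
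\item $Q_j$ is the maximum of $1$, of $\gamma_j(S/U)$ for all colons $U$, and of
$\kappa_j(\aa_i)/(i+1)^j$ for all staircase ideals $\aa_i$.
\item $\sigma_j$ is the maximum of $2d$, of $\nu_j$, and of $\tau_i(M)$ for
$-1\le i\le j$, where $M$ runs over the module $I$ and all $S/J$ and $S/U$.
\end{itemize}
We put $\nu_{-1}=0$, $P_{-1}=1$ and $\sigma_{-1}=2d$.

The point $L_0$ is not a zero of some generator of $I$. That generator
annihilates $H^0(I|_0)$, and it annihilates all $(S/J)|_0$ and $(S/U)|_0$. Hence
\begin{equation}\label{start}
\nu_0=b_0=0,\qquad P_0=Q_0=1,\qquad\sigma_0=2d.
\end{equation}
The first formula in \eqref{stair} gives, by induction on $l$,
\begin{equation}\label{taustair}
\tau_i(\aa_l)\le w_l+\sigma_j\qquad(-1\le i\le j).
\end{equation}
A layer of depth at least $j+1$, and each of its colons, contains
$t_1,\ldots,t_{j+1}$. Its quotient ring therefore has zero sheaf on $L_j$ and
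$\tau_j\le1$. So at level $j$ only parents of depth at most $j$ matter.

The next lemma uses the fact that a nilpotent operator on a space of bounded
dimension has few long Jordan blocks.

\begin{Lemma}\label{torsion}
Let $j\ge1$. Then $\nu_j\le\nu_{j-1}+b_j$. Let $J$ be a parent and
$a\ge2\nu_{j-2}$.

{\rm(a)} $a\,h^0_{j-1}(T,-1)\le2b_{j-1}$.

{\rm(b)} Let $p\in L_j$ be a zero of $t$, and let $z$ be general among the linear
forms vanishing at $p$. If $\mu$ is the length of the kernel of $z$ on the sheaf
of $S/U$ on $L_j$, then $(a+1)\mu\le2b_j+2\nu_{j-1}b_{j-1}$.
\end{Lemma}

\begin{proof}
Let $\cO_J$ be the sheaf of $S/J$ on $L_j$, and let $\cT$ be its subsheaf of
sections killed by a power of $t$. We omit twists. A subsheaf of $\cO_J$ of finite
length has length at most $b_j$. The sheaf $t^{\nu_{j-1}}\cT$ vanishes along
$L_{j-1}$, so it has finite length and is killed by $t^{b_j}$. This proves the
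first inequality. In the same way $t^{\nu_{j-2}}\cT$ has dimension at most one.

(a) Work on $L_{j-1}$ and put $\nu=\nu_{j-2}$. For $c\ge\nu$ the lengths of
$t^c\cT/t^{c+1}\cT$ are non-increasing, and their sum is at most $b_{j-1}$. The
sheaf of $T$ is the kernel of $t$ on $t^a\cT$, so it has the same length as
$t^a\cT/t^{a+1}\cT$. This length is at most $b_{j-1}/(a-\nu+1)$, and
$a\le2(a-\nu)$.

(b) The sheaf of $S/U$ is $t^a\cO_J$. The kernel of $z$ on it is supported at
$p$, so it lies in $t^a\cO_J\cap\cT=t^a\cT$. Put $c=\lceil a/2\rceil$ and
$\cY=t^{a-c}\cT$. Then $\dim\cY\le1$ and $t^a\cT=t^c\cY$. Let $\cY_0$ be the
largest subsheaf of $\cY$ of finite length. The degree of $\cY/\cY_0$ is the
length of the restriction of $\cY$ to $L_{j-1}$. It is at most $b_{j-1}$, and it
is zero if $a-c\ge\nu_{j-1}$.

On a sheaf of dimension at most one, the kernel of $z$ is not longer than the
cokernel. Since $t^c\cY/t^c\cY_0$ is a quotient of $\cY/\cY_0$, we get
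$$\mu\le\ell(t^c\cY_0/zt^c\cY_0)+\deg(\cY/\cY_0).$$
The first term is concentrated at $p$. As $t$ also vanishes at $p$,
semicontinuity bounds it by $\ell(t^c\cY_0/t^{c+1}\cY_0)\le b_j/(c+1)$. Finally
$a+1\le2(c+1)$, and $a+1\le2\nu_{j-1}$ whenever $a-c<\nu_{j-1}$.
\end{proof}

\section{Cohomology of the layers}

In this section and the next we fix a level $j\ge1$ and abbreviate
$\sigma=\sigma_{j-2}$. The notation $X\lesssim Y$ means $X\le2^{Bj^2}Y$ for an
absolute constant $B$. By Lemma \ref{reg}, the modules $I^{(j-1)}$,
$(S/J)^{(j-1)}$ and $(S/U)^{(j-1)}$ have regularity less than $\sigma$. By the
second sequence in \eqref{seq}, Lemma \ref{mumford}(b) then applies to every $T$.

\begin{Proposition}\label{P}
$P_j\lesssim\sigma P_{j-1}+Q_{j-1}$.
\end{Proposition}

\begin{proof}
Write $P=P_{j-1}$ and $Q=Q_{j-1}$. First we show that
$\ell(N_{j-1}(I))\le\sigma P$. For $j=1$ this length is at most $d$. For $j\ge2$
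the module $N_{j-1}(I)\cong H^1(I^{(j-1)})$ lives in degrees $0\le s<\sigma$. By
\eqref{basic} each of its graded pieces has dimension at most
$\ell(N_{j-2}(I))\le P$.

The kernel of $y_j$ on $H^1((S/I)^{(j)})$ is, up to a shift, a quotient of
$N_{j-1}(I)$. Therefore
\begin{equation}\label{depth0}
h^0_j(S/I,-1)\le\sigma P.
\end{equation}

Now let $J$ be a parent and $a\ge0$. Restricting to $L_{j-1}$ in the degrees
$-a,\ldots,-1$ and using $T(-a)\subseteq S/J$, we obtain
$$h^0_j(T,-1)\le h^0_j(S/J,-1)+a\,h^0_{j-1}(T,-1).$$
The last term is at most $2\sigma P$. This is clear for $a<2\nu_{j-2}$, because
$\nu_{j-2}\le\sigma$, and otherwise it follows from Lemma \ref{torsion}(a). Thus
\begin{equation}\label{h0T}
h^0_j(T,-1)\le h^0_j(S/J,-1)+2\sigma P.
\end{equation}

Let $\chi_j(M)=\sum_q(-1)^qh^q_j(M,-1)$. The two sequences \eqref{seq} give
$$\chi_j(S/J')=\chi_j(T)+\chi_{j-1}(S/U^+).$$
The last term is at most $Q$. By Lemma \ref{mumford},
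$$\chi_j(S/J')\ge h^0_j(S/J',-1)-\sigma P,\qquad
\chi_j(T)\le h^0_j(T,-1)-h^1_j(T,-1)+\sigma P.$$
Together with \eqref{h0T} this yields
\begin{equation}\label{child}
h^0_j(S/J',-1)+h^1_j(T,-1)\le h^0_j(S/J,-1)+4\sigma P+Q.
\end{equation}
Start from \eqref{depth0} and apply \eqref{child} at most $j+1$ times. With
\eqref{h0T} we find that all the numbers $h^0_j(S/J,-1)$, $h^0_j(T,-1)$ and
$h^1_j(T,-1)$ are $\lesssim\sigma P+Q$. Lemma \ref{mumford} completes the proof.
\end{proof}

The colons satisfy a weaker estimate than the layers. Put
$$R_j:=P_j+\nu_{j-1}b_{j-1}+\sigma Q_{j-1}.$$

\begin{Proposition}\label{Q}
$Q_j\lesssim R_j$.
\end{Proposition}

\begin{proof}
We first show that every colon $U=J:t^a$ satisfies
\begin{equation}\label{h0U}
h^0_j(S/U,-1)\le R_j.
\end{equation}
Increasing $a$ beyond $\nu_{j-1}$ divides the sheaf on $L_j$ by a subsheaf of
finite length, and this does not increase $h^0$. So we may assume
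$a\le\nu_{j-1}$. Since $(S/U)(-a)\subseteq S/J$,
$$h^0_j(S/U,-1)\le b_j+\sum_{s=-a}^{-1}h^0_{j-1}(S/U,s).$$
Put $\nu=\nu_{j-2}$. The terms with $s\ge-\nu$ contribute at most
$\sigma Q_{j-1}$. For $s<-\nu$ the same finite length argument on $L_{j-1}$ gives
$$h^0_{j-1}(S/U,s)\le h^0_{j-1}(S/(J:t^\nu),s)\le h^0_{j-1}(S/J,s+\nu)\le b_{j-1}.$$
This proves \eqref{h0U}. By Lemma \ref{mumford}(a) we get $\gamma_j(S/U)\le3R_j$.

Next consider consecutive staircase ideals $\bb=\aa_{l-1}$ and $\aa=\aa_l$. Put
$w=w_l$ and $U=J_{l-1}:t_l^{\alpha_l+1}$. By \eqref{stair},
$\aa^{(j)}/\bb^{(j)}$ is a cyclic module generated in degree $w$, whose sheaf is
that of $(S/U)(-w)$. So for $s<w$ there is an exact sequence
$$0\To N_j(\bb)_s\To N_j(\aa)_s\To H^0\big(L_j,\widetilde{S/U}(s-w)\big),$$
and $y_j$ acts injectively on the terms on the right.

Let $K_s(\aa)$ be the dimension of the kernel of $y_j$ on $N_j(\aa)_s$. We obtain
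$K_s(\aa)=K_s(\bb)$ for $s\le w-2$. Since $N_j(\aa)$ has finite length,
$$\sum_{s\ge w-1}K_s(\aa)=\dim N_j(\aa)_{w-1}
+\sum_{s\ge w}\dim\big(N_j(\aa)/y_jN_j(\aa)\big)_s.$$
By the exact sequence and \eqref{h0U}, the first term on the right is at most
$$\dim N_j(\bb)_{w-1}+R_j\le\sum_{s\ge w-1}K_s(\bb)+R_j.$$
The module $N_{j-1}(\aa)$ vanishes in degrees $\ge w+\sigma$. For $j\ge2$ this
follows from \eqref{taustair} and Lemma \ref{reg}, and for $j=1$ from
$\sigma\ge d$. By \eqref{basic} the second term is therefore at most
$\sigma\kappa_{j-1}(\aa)$. Hence
$$\kappa_j(\aa_l)\le\kappa_j(\aa_{l-1})+R_j+\sigma(l+1)^{j-1}Q_{j-1}.$$
Also $\kappa_j(I)\le\ell(N_{j-1}(I))\le P_j$ by \eqref{basic}. Summing over $l$
gives $\kappa_j(\aa_i)\le2(i+1)^jR_j$.
\end{proof}

\section{Special hyperplanes}

To apply Proposition \ref{ann} at a given point we need $\kappa(\aa,z)$ for a
hyperplane through that point, and such a hyperplane is not general. We show that
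at the relevant points $R_j$ is still a bound, however large the exponents of the
staircase are.

\begin{Proposition}\label{special}
Let $\aa=\aa_i$ be a staircase ideal and let $p\in L_j$ be a common zero of
$t_1,\ldots,t_i$. If $z$ is general among the linear forms vanishing at $p$, then
$\kappa(\aa,z)\lesssim R_j$.
\end{Proposition}

\begin{proof}
Since $p$ exists, $i\le j$. A general pencil of hyperplanes of $L_j$ has exactly
one member through $p$, and it is general among the hyperplanes through $p$. So
we may keep $L_j$ fixed and choose $y_0,\ldots,y_j$ general in such a way that
$z,y_j$ span the same space as $y_{j-1},y_j$.

For $0\le l\le i$ let $E_l$ be the quotient of $\aa_l^{(j)}/z\aa_l^{(j)}$ by its
$H^0$. The hyperplane $z=0$ contains no associated point of the sheaf of
$S/\aa_l$, except possibly $p$. Hence the only possible associated primes of $E_l$
are $(z)$ and the ideal of $p$, and $y_j$ is a non-zerodivisor on $E_l$. Moreover
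$E_l/y_jE_l$ is the quotient of $\aa_l|_{j-2}$ by a submodule of finite length.
Put
$$D_l(s):=\dim\big(\aa_l^{(j-1)}\big)_s-\dim(E_l)_s.$$
The quotients of $\aa^{(j)}$ by $z$ and by $y_j$ have the same Hilbert function.
Therefore
\begin{equation}\label{sumD}
\kappa(\aa,z)=\kappa_j(\aa)+\sum_{s\ge0}D_i(s).
\end{equation}
We bound $D_i(s)$ in three ways.

(1) {\it For all $s$ we have $D_i(s)\le\kappa_{j-1}(\aa)$.} The first difference
of the Hilbert function of $E_i$ is at least the Hilbert function of
$\aa^{(j-2)}$. The first difference for $\aa^{(j-1)}$ exceeds the latter by the
Hilbert function of $H^0(\aa^{(j-1)}/y_{j-1}\aa^{(j-1)})$, a module of length
$\kappa_{j-1}(\aa)$.

(2) {\it For $s\ge w_l+\sigma$ we have $D_l(s)=0$.} The modules $E_l$ and
$\aa_l^{(j-1)}$ have the same Hilbert polynomial. By \eqref{taustair} and Lemma
\ref{reg}(a), both have regularity less than $w_l+\sigma$.

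(3) {\it For $w_{l-1}+\sigma\le s<w_l$ we have $D_i(s)\le\mu_l$, where $\mu_l$ is
the length of the kernel of $z$ on the sheaf of $S/(J_{l-1}:t_l^{\alpha_l})$.} In
such a degree $\aa$ and $\aa_{l-1}$ coincide. So $(E_{l-1})_s\to(E_i)_s$ is
surjective, and by (2) its kernel has dimension $D_i(s)$. This kernel embeds into
the sections of the kernel of the sheaf map induced by $E_{l-1}\to E_i$. By the
snake lemma, that sheaf is the kernel of $z$ on the sheaf of $\aa/\aa_{l-1}$. By
\eqref{stair} it has length at most $\mu_l$.

At most $(i+1)\sigma$ degrees $s\ge0$ are covered neither by (3) nor by (2) with
$l=i$. The $l$th interval in (3) contains at most $\alpha_l+1$ degrees. Hence
\eqref{sumD} gives
$$\kappa(\aa,z)\le\kappa_j(\aa)+(i+1)\sigma\kappa_{j-1}(\aa)
+\sum_{l=1}^i(\alpha_l+1)\min\{\mu_l,\kappa_{j-1}(\aa)\}.$$
If $\alpha_l<2\nu_{j-2}$, the $l$th summand is at most
$2\sigma\kappa_{j-1}(\aa)$. Otherwise it is at most $2b_j+2\nu_{j-1}b_{j-1}$ by
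Lemma \ref{torsion}(b). Since $i\le j$, we have
$\kappa_{j-1}(\aa)\lesssim Q_{j-1}$, and $\kappa_j(\aa)\lesssim R_j$ by
Proposition \ref{Q}.
\end{proof}

\begin{Proposition}\label{sigma}
$\sigma_j\lesssim\sigma_{j-1}+R_j$.
\end{Proposition}

\begin{proof}
Write $\rho=\sigma_{j-1}$, and let $K\lesssim R_j$ be the bound of Proposition
\ref{special}. By Lemma \ref{torsion} we have $\nu_j\le\rho+P_j$. Propositions
\ref{ann} and \ref{special} apply to $\aa_0=I$ at every point of $L_j$, so Lemma
\ref{reg}(b) gives $\tau_j(I)\le\rho+(j+1)K$. Since
$N_j(I)\cong H^1(I^{(j)})$, Lemma \ref{reg}(a) gives $\tau_j(S/I)\le\rho$.

Let $J$ be a parent of depth $i-1$, and put $u=\tau_j(S/J)$. We claim that every
colon $U=J:t_i^a$ satisfies
\begin{equation}\label{tauU}
\tau_j(S/U)\le\rho+(j+1)(u+\nu_j+\rho+K).
\end{equation}
Increasing $a$ beyond $\nu_j$ divides $(S/U)|_j$ by a submodule of finite length,
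which does not increase $\tau_j$. The case $a=0$ is trivial. So assume
$1\le a\le\nu_j$, and put $N=H^0((S/U)|_j)$. Given $p\in L_j$, choose a linear
form $y$ with $y(p)\ne0$. We exhibit a form which annihilates $N$ and does not
vanish at $p$.

If $t_l(p)\ne0$ for some $l<i$, we take $t_l\in U$.

If $t_i(p)\ne0$, we take $t_i^ay^u$. Indeed, multiplication by $t_i^a$ on $S/U$
factors through $S/J$, and $y^u$ annihilates $H^0((S/J)|_j)$.

There remains the case in which $t_1,\ldots,t_i$ all vanish at $p$. Take the
staircase with $J_{i-1}=J$ and $\alpha_i=a-1$. By \eqref{stair} there is an exact
sequence
$$H^0(\aa_i|_j)\To N(-w_i)\To H^1\big(\aa_{i-1}^{(j)}\big).$$
The last module vanishes in degrees $\ge w_i+\rho$, by \eqref{taustair} and Lemma
\ref{reg}(a). By Propositions \ref{ann} and \ref{special}, the first module is
annihilated by a form $\Delta$ with $\deg\Delta\le K$ and $\Delta(p)\ne0$. Then
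$\Delta y^\rho$ annihilates $N$.

Now \eqref{tauU} follows from Lemma \ref{reg}(b). The first sequence in
\eqref{seq} gives an exact sequence
$$H^0((S/U)|_j)\To H^0((S/J')|_j)\To H^1\big((S/U^+)^{(j)}\big)(-1),$$
whence
\begin{equation}\label{tauJ}
\tau_j(S/J')\le\max\{\tau_j(S/U),\rho\}.
\end{equation}
It suffices to apply \eqref{tauU} and \eqref{tauJ} at most $j+1$ times. This
introduces a factor at most $(j+2)^{j+2}$.
\end{proof}

\section{Degree bounds}

At the top level $S|_{n-1}=S$, and we return to the layers themselves.

\begin{Lemma}\label{top}
For all layers $J$ and colons $U$, the rings $S/J$ and $S/U$ have regularity less
than $\sigma_{n-2}$. For every parent $J$ we have $J:t^a=J:t^\infty$ if
$a\ge\nu_{n-1}+\sigma_{n-2}$.
\end{Lemma}

\begin{proof}
Lemma \ref{reg}(a) controls the local cohomology modules $H^q$ with $q\ge1$, and
also $H^0(S/I)\cong H^1(I)$. Since $(S/U)(-a)\subseteq S/J$, we have
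$\tau_{n-1}(S/U)\le\tau_{n-1}(S/J)$. Together with \eqref{tauJ} this gives
$\tau_{n-1}\le\sigma_{n-2}$ for all these rings, by induction on the depth.
Finally $t^{\nu_{n-1}}$ maps $(J:t^\infty)/J$ into $H^0(S/J)$, which is
annihilated by $t^{\sigma_{n-2}}$.
\end{proof}

Put $V_j=\max\{Q_j,\sigma_j\}$. By \eqref{start} and Propositions \ref{P},
\ref{Q} and \ref{sigma}, we have $V_0=2d$, and $P_1$ and $V_1$ are at most an
absolute constant times $d$. Lemma \ref{torsion} gives
$\nu_j\le b_1+\cdots+b_j$. So, with $\beta_j=\max\{b_0,\ldots,b_j\}\le P_j$, the
same propositions give an absolute constant $B$ such that for $j\ge2$
\begin{equation}\label{rec}
\begin{aligned}
P_j&\le2^{Bj^2}\max\{V_{j-2}P_{j-1},\ V_{j-1}\},\\
V_j&\le2^{Bj^2}\max\{P_j,\ \beta_{j-1}^2,\ V_{j-2}V_{j-1}\}.
\end{aligned}
\end{equation}

\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $k$ be any
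field and $n\ge2$, and let $I\subset k[x_1,\ldots,x_n]$ be a non-zero proper ideal
generated by forms of degree at most $d$. Then, in the given coordinates,
$$\delta(I)\le(Cd)^{e_{n-1}},\qquad\reg(S/\In(I))\le(Cd)^{e_{n-1}}.$$
\end{Theorem}

\begin{proof}
Take $r=n$. Put $e_{-1}=e_0=1/2$, so that $e_j=e_{j-1}+2e_{j-3}$ for all $j\ge2$.
Induction gives $\lambda^j/2\le e_j\le\lambda^j$ for $j\ge0$, and for $j\ge2$
\begin{equation}\label{ineq}
e_j\le2e_{j-1},\qquad2e_{j-2}\le e_j,\qquad e_{j-3}+e_{j-2}\le e_{j-1}.
\end{equation}
Indeed, the first inequality is immediate for $j\le2$ and the other two for $j=2$.
For $j\ge3$ the first follows from the second at $j-1$, the second from the first
at $j-2$, and the third from the first at $j-3$.

We claim that, for a sufficiently large absolute constant $A$ and all $j\ge1$,
$$P_j\le2^{A\lambda^j-2Bj^2}d^{\,e_j},\qquad
V_j\le2^{2A\lambda^{j-1}-2Bj^2}d^{\,2e_{j-1}}.$$
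By \eqref{ineq} the exponents of $d$ are preserved by \eqref{rec}, where we use
$\beta_{j-1}\le P_{j-1}$. Hence the claim holds for $j\le11$ if $A$ is large.
For $j\ge12$ we compare the powers of $2$. The three products in \eqref{rec} are
handled by
$$\lambda^{j-1}+2\lambda^{j-3}=\lambda^j,\qquad1+\lambda\le\lambda^2,\qquad
(j-1)^2+(j-2)^2\ge\tfrac32j^2.$$
The two remaining terms are handled by
$A\lambda^{j-2}(\lambda^2-2)\ge3Bj^2$ and $A\lambda^{j-1}(2-\lambda)\ge Bj^2$,
which hold for all $j$ if $A$ is large. This proves the claim.

It follows that
$$\nu_{n-1}+\sigma_{n-2}\le nP_{n-1}+V_{n-2}
\le(n+1)2^{A\lambda^{n-1}}d^{\,e_{n-1}}.$$
By Lemma \ref{revlex} with $i=n$ and Lemma \ref{top}, this number bounds every
exponent in every minimal generator of $\In(I)$. Hence $n$ times this number
bounds the degree of the least common multiple of the generators. By the Taylor
resolution it then bounds $\reg(S/\In(I))$ as well as $\delta(I)$. Since
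$e_{n-1}\ge\lambda^{n-1}/2$, the factor $n(n+1)2^{A\lambda^{n-1}}$ is at most
$C^{e_{n-1}}$ for an absolute constant $C$.
\end{proof}

\begin{Corollary}\label{affine}
Let $f_1,\ldots,f_m\in k[x_1,\ldots,x_n]$ be polynomials of degree at most $d$.
Their ideal has a Gr\"obner basis for the degree reverse lexicographic order
whose elements have the form $\sum g_if_i$ with $\deg g_if_i\le(Cd)^{e_n}$. The
elements of the reduced basis also have degree at most $(Cd)^{e_n}$.
\end{Corollary}

\begin{proof}
Homogenize the $f_i$ with a new last variable and apply Theorem \ref{main}.
Setting the new variable equal to $1$ turns the resulting Gr\"obner basis into a
Gr\"obner basis of the given ideal.
\end{proof}

The term $\beta_{j-1}^2$ in \eqref{rec} involves only parents. So it is of lower
order when the depth is bounded. Let $F_1=F_2=1$, $F_3=2,\ldots$ be the Fibonacci
numbers.

\begin{Theorem}\label{few}
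Let $0\le r\le n$ and $\theta=(2/\varphi)^r$. The following hold with implied
constants depending only on $n$.

{\rm(a)} Every layer of depth at most $r$, and every colon of a layer of depth
less than $r$, has regularity $O(d^{\theta\varphi^{n-2}})$. For $r=0$ we have
more precisely $\reg(S/I)=O(d^{F_{n-1}})$.

{\rm(b)} After a general linear change of $x_1,\ldots,x_{n-r}$ among themselves
we have $\delta(I)=O(d^{\theta\varphi^{n-1}})$.
\end{Theorem}

\begin{proof}
We show by induction on $r$ that $P_j$ and $V_j$ are $O(d^{\theta\varphi^j})$. For
$r=0$ we have $\beta_j=0$, and \eqref{rec} gives the better exponent
$F_{j+1}\le\varphi^j$. For $r\ge1$ the parents are the layers of depth at most
$r-1$. By the inductive hypothesis $\beta_{j-1}^2$ has exponent at most
$2(2/\varphi)^{r-1}\varphi^{j-1}=\theta\varphi^j$. Since
$\varphi^{j-2}+\varphi^{j-1}=\varphi^j$, the assertion follows from \eqref{rec}
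by induction on $j$. Now Lemma \ref{top} gives (a).

In (b) the change of variables fixes $t_1,\ldots,t_r$, and it puts each of the
finitely many layers of depth $r$ into general coordinates. By [BS], the initial
ideal of such a layer $J$ is generated in degrees at most $\reg(S/J)+1$. We
conclude by Lemma \ref{revlex} with $i=r$ and Lemma \ref{top}.
\end{proof}

\noindent{\it Remark.} The homogenization of an ideal $(f_1,\ldots,f_m)$ in $n$
variables is a colon of the ideal of the homogenized $f_i$ in $n+1$ variables.
Theorem \ref{few}(a) with $r=1$ therefore bounds its regularity by
$O(d^{2\varphi^{n-2}})$.\sk

\noindent{\bf Example.} The following ideal is a homogeneous form of an example
of Masser and Philippon (see [Br]). For $n\ge3$ let
$$I=(x_1^d,\ x_1x_{n-1}^{d-1}-x_2^d,\ \ldots,\
x_{n-3}x_{n-1}^{d-1}-x_{n-2}^d,\ x_{n-2}x_{n-1}^{d-1}-x_n^d).$$
It is a complete intersection of $n-1$ forms, so $\reg(S/I)=(n-1)(d-1)$. The
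variable $x_{n-1}$ is a non-zerodivisor on $S/I$, and setting it equal to $1$
gives the ring $k[x_n]/(x_n^{d^{n-1}})$. Hence $x_n^a\in I$ if and only if
$a\ge d^{n-1}$. Since $x_n^a$ is the smallest monomial of its degree,
$x_n^{d^{n-1}}$ is a minimal generator of $\In(I)$. Thus $\delta(I)\ge d^{n-1}$,
and the exponent in Theorem \ref{main} cannot be lowered for $n\le4$.

\section*{References}

\noindent[BM] D.~Bayer and D.~Mumford, What can be computed in algebraic
geometry?, in: Computational Algebraic Geometry and Commutative Algebra
(Cortona, 1991), Cambridge University Press, 1993, 1--48.\par
\noindent[BS] D.~Bayer and M.~Stillman, A criterion for detecting
$m$-regularity, Invent. Math. 87 (1987), 1--11.\par
\noindent[Br] W.D.~Brownawell, Bounds for the degrees in the Nullstellensatz,
Ann. of Math. 126 (1987), 577--591.\par
\noindent[CS] G.~Caviglia and E.~Sbarra, Characteristic-free bounds for the
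Castelnuovo-Mumford regularity, Compos. Math. 141 (2005), 1365--1373.\par
\noindent[CFN] M.~Chardin, A.L.~Fall and U.~Nagel, Bounds for the
Castelnuovo-Mumford regularity of modules, Math. Z. 258 (2008), 69--80.\par
\noindent[D] T.W.~Dub\'e, The structure of polynomial ideals and Gr\"obner bases,
SIAM J. Comput. 19 (1990), 750--773.\par
\noindent[E] D.~Eisenbud, Commutative Algebra with a View Toward Algebraic
Geometry, Springer, 1995.\par
\noindent[Ga] A.~Galligo, Th\'eor\`eme de division et stabilit\'e en
g\'eom\'etrie analytique locale, Ann. Inst. Fourier 29 (1979), 107--184.\par
\noindent[Gi] M.~Giusti, Some effectivity problems in polynomial ideal theory,
in: EUROSAM 84, Lecture Notes in Comput. Sci. 174, Springer, 1984, 159--171.\par
\noindent[GLP] L.~Gruson, R.~Lazarsfeld and C.~Peskine, On a theorem of
Castelnuovo, and the equations defining space curves, Invent. Math. 72 (1983),
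491--506.\par
\noindent[HPS] A.~Hashemi, H.~Parnian and W.M.~Seiler, Degree upper bounds for
involutive bases, Math. Comput. Sci. 15 (2021), 233--254.\par
\noindent[He] G.~Hermann, Die Frage der endlich vielen Schritte in der Theorie
der Polynomideale, Math. Ann. 95 (1926), 736--788.\par
\noindent[Ho] L.T.~Hoa, Finiteness of Hilbert functions and bounds for
Castelnuovo-Mumford regularity of initial ideals, Trans. Amer. Math. Soc. 360
(2008), 4519--4540.\par
\noindent[MM] E.W.~Mayr and A.R.~Meyer, The complexity of the word problems for
commutative semigroups and polynomial ideals, Adv. Math. 46 (1982), 305--329.\par
\noindent[MR] E.W.~Mayr and S.~Ritscher, Dimension-dependent bounds for Gr\"obner
bases of polynomial ideals, J. Symbolic Comput. 49 (2013), 78--94.\par
\noindent[Mu] D.~Mumford, Lectures on Curves on an Algebraic Surface, Princeton
University Press, 1966.\par
\noindent[T] N.V.~Trung, Evaluations of initial ideals and Castelnuovo-Mumford
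regularity, Proc. Amer. Math. Soc. 130 (2002), 1265--1274.\par
\noindent[Y] C.K.~Yap, A new lower bound construction for commutative Thue
systems with applications, J. Symbolic Comput. 12 (1991), 1--27.

\end{document}
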